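\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}

\def\Cox{\hfill \Box}
\def\ee{\epsilon}
\def\dd{\delta}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\F{{\cal F}}
\def\EE{{\cal E}}
\def\one{{\bf 1}}

\begin{document}

\begin{center}
{\Large \bf Exceptional planes of percolation in three dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.2in}

{\bf ABSTRACT:}

\noindent Place unit balls at the points of a Poisson process in $\R^3$,
at the intensity that makes the section by a fixed plane critical.
A fixed section has no unbounded component.  It is shown that some
sections do, and that such planes pass through any given line.
Benjamini and Schramm found exceptional planes in $\R^4$.  The result
holds as well for the nodal set of the Bargmann--Fock field, and for
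every isotropic local function of a Poisson or white noise whose
planar sections are not subcritical.

\section{Introduction}

Let $Z$ be the union of the closed unit balls centered at the points
of a Poisson process of intensity $\lambda$ in $\R^3$.  The
intersection of $Z$ with a fixed plane is a Poisson system of discs
with random radii.  It has a critical intensity $\lambda_c \in
(0,\infty)$, above which there is an unbounded component and at or
below which there is none \cite{ATT}.  At $\lambda_c$, then, almost
every plane meets $Z$ in bounded components.  There are uncountably
many planes, and one may ask whether all of them do.

Questions of this kind are best understood when the parameter is
time.  H\"aggstr\"om, Peres and Steif \cite{HPS} introduced dynamical
percolation, and it is now known that the critical process percolates
at exceptional times on the triangular lattice \cite{SS} and on the
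square lattice \cite{GPS}.  The question about planes is due to
Benjamini and Schramm \cite{BS}, who proved in 1998 that exceptional
planes exist for Poisson balls in $\R^4$.  The fourth dimension is a
real help.  Two typical planes through the origin of $\R^4$ meet
nowhere else, so their sections are independent outside a bounded set.
Two planes through the origin of $\R^3$ share a line, which an
unbounded path may cross at every scale.  As far as I know, the
three-dimensional case has remained open.

The same question arises for nodal sets.  The Bargmann--Fock field is
the centered Gaussian field on $\R^3$ with covariance $\exp
(-|x-y|^2/2)$.  Its zero set meets a fixed plane in bounded curves
\cite{Al}, which cross annuli at all scales with probability bounded
away from zero \cite{BG}.  Duminil-Copin, Rivera, Rodriguez and
Vanneuville \cite{DRRV} showed that the zero set in space has an
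unbounded component, for this and other positively correlated fields.
Garban and Vanneuville have conjectured that it even contains an
unbounded curve lying in a horizontal plane; see \cite{GV} and
\cite[Section 1.1]{DRRV}.  It does not seem to have been known whether
it contains an unbounded curve lying in any plane at all.

Both questions turn out to depend on very little besides isotropy.
By {\em the noise} I will mean either a homogeneous Poisson process,
possibly with independent marks, or a white noise on $\R^3$.  A random
closed set $Z \subseteq \R^3$ is {\em invariant} if it is a function
of the noise and their joint law is preserved by isometries.  It is
{\em local}, with range $\ell$, if in addition $Z \cap K$ is
determined by the noise within distance $\ell$ of $K$, for every
compact $K$.  Let $H$ be the plane $x_3 = 0$, and let $B(r)$ and
$D(r)$ be the closed balls of radius $r$ about the origin in $\R^3$
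and in $H$.  A superscript $\theta$ denotes rotation through the angle
$\theta$ about the $x_1$-axis.  Define
$$\EE = \{ \theta : Z \cap H^\theta \mbox{ has an unbounded
   component} \} .$$
A {\em continuum} is a compact connected set.  Say that $Z$ is {\em
subcritical in the plane} if the probability that some continuum in
$Z \cap H$ joins $D(1)$ to $\partial D(r)$ decays exponentially in
$r$.  The main result is as follows.

\begin{thm} \label{th local}
There is an absolute constant $\gamma > 0$ with the following
property.  If $Z$ is local and is not subcritical in the plane, then
almost surely
\begin{equation} \label{eq main}
\dim (\EE \cap I) \geq \gamma \quad \mbox{for every nondegenerate
   interval } I ,
\end{equation}
where $\dim$ is Hausdorff dimension.
\end{thm}
This settles the problem of Benjamini and Schramm in $\R^3$.
\begin{thm} \label{th balls}
Let $Z$ be the union of Poisson unit balls in $\R^3$.  If $\lambda
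\geq \lambda_c$ then~(\ref{eq main}) holds almost surely.  If
$\lambda < \lambda_c$ then almost surely no plane meets $Z$ in a set
with an unbounded component.
\end{thm}
The Bargmann--Fock field is the convolution of white noise with
$(2/\pi)^{3/4} e^{-|x|^2}$.  Its zero set is not local, but the proof
has enough room to spare.
\begin{thm} \label{th nodal}
Let $f = q * W$, where $W$ is white noise on $\R^3$ and $q$ is a
nonzero radial Schwartz function.  Then~(\ref{eq main}) holds almost
surely for $Z = \{ f = 0 \}$, again with an absolute constant
$\gamma > 0$.
\end{thm}

{\em Remarks:}

\noindent{1. } By invariance, the $x_1$-axis may be replaced by any
fixed line.  No monotonicity or positive association is assumed; in
particular $q$ may change sign.

\noindent{2. } Theorem~\ref{th nodal} does not prove the conjecture of
Garban and Vanneuville.  Their planes are parallel, whereas the planes
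$H^\theta$ move apart at infinity, and the proof uses this.

\noindent{3. } The method is adapted from Pemantle \cite{Pe}.  To
estimate how much of a segment is covered by a Wiener sausage, he
writes the covered measure as the last term of a martingale and uses
symmetry to bound the quadratic variation, whatever has been covered
so far.  Here the measure is that of a set of good angles, and the
martingale comes from revealing the noise along the line that two
planes share.  The passage from there to a set of positive dimension
is the second moment method, used for percolation in \cite{BS,SS}.
Lemma~\ref{lem wiggle} is a form of the theorem of Aizenman and
Burchard \cite{AB} on tortuous curves.  That critical percolation is
insensitive to a thin neighborhood of a curve is a theme of Schramm
and Smirnov \cite{SSm}, and rotations are exploited in another way
in \cite{DRRV}.

The rest of this section derives Theorem~\ref{th balls} from
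Theorem~\ref{th local}.  Section~2 contains the martingale lemma,
which reduces the problem to an estimate for arms in a single plane.
Section~3 proves that estimate, and Section~4 completes the proofs of
Theorems~\ref{th local} and~\ref{th nodal}.  Routine arguments are
collected in the appendix.

A closed set {\em crosses} an annulus if it contains a continuum that
lies in the annulus and meets both boundary circles.  It crosses a
rectangle if it contains a continuum that lies in the rectangle and
meets both short sides.  Shorter crossings will often be cut out of
longer ones.  This is justified by the boundary bumping theorem: if
$U$ is a proper subset of a continuum, then the closure of each
component of $U$ meets the relative boundary of $U$.  The following
standard criterion is proved in the appendix.

\begin{pr} \label{pr block}
There is an absolute constant $p_0 > 0$ such that the following hold
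whenever $Z$ is local with range $\ell$ and $r \geq 3 \ell$.
\begin{quote}
$(i)$ If $Z$ crosses the annulus $\{ x \in H : r \leq |x| \leq 2r \}$
with probability at most $p_0$, then $Z$ is subcritical in the plane.

$(ii)$ If $Z$ crosses a $4r \times r$ rectangle in $H$ with
probability at least $1 - p_0$, then $Z \cap H$ almost surely has an
unbounded component.
\end{quote}
\end{pr}

\noindent{\sc Proof of Theorem~\ref{th balls} from
Theorem~\ref{th local}}:  Let $\lambda \geq \lambda_c$ and suppose
that $Z$ is subcritical in the plane.  A union bound shows that for
some large $r$ the probability in Proposition~\ref{pr block}$(i)$ is
less than $p_0$.  This probability is continuous in $\lambda$, so the
model is subcritical in the plane at some intensity greater than
$\lambda_c$, which is absurd.  Thus Theorem~\ref{th local} applies.

Now let $\lambda < \lambda_c$.  By \cite{ATT}, the probability that
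$Z \cap H$ joins opposite sides of a rectangle of any fixed shape
tends to zero as the rectangle is dilated.  The probability in $(i)$
is therefore less than $p_0$ for some $r \geq 6$.  Let $Z_h$ be the
union of the balls with the same centers and radius $1+h$.  As
$h \downarrow 0$, the event that $Z_h$ crosses the annulus decreases
to the event that $Z$ does.  Hence $Z_h$ is subcritical in the plane
for some $h \in (0,1)$.

Fix $k$.  For each $R$ there is a deterministic family of $O(R^2)$
planes such that every plane meeting $B(k)$ stays within $h$ of one
of them throughout $B(R)$.  A planar continuum in $Z \cap B(R)$ from
$B(k)$ to $\partial B(R)$ thus projects to a continuum in $Z_h$ that
lies in a plane of the family, meets $B(k+1)$ and leaves $B(R-1)$.
This has probability $O(R^2 e^{-cR})$.  Let $R \rightarrow \infty$
and take the union over $k$.  $\Cox$

\section{Reduction to one plane and the martingale lemma}

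For a Borel set $U \subseteq \R^3$ let $\F_U$ be the $\sigma$-field
of the noise in $U$, and write $\rho_U = \E (\rho \mid \F_U)$.
Since the noises in disjoint sets are independent,
\begin{equation} \label{eq product}
(\rho_U)_V = \rho_{U \cap V} .
\end{equation}
The norm $\Vert \cdot \Vert$ is that of $L^2 (\P)$, and $C$ denotes a
constant that may change from line to line.

Think of $A$ as the event that $Z \cap H$ has a very long arm starting
near the origin.  The aim is to show that the measure of $\{ \theta :
A^\theta \mbox{ occurs} \}$ is comparable to its mean with probability
bounded below.  Informally the reason is this.
\begin{quotation}
The events $A$ and $A^\theta$ interact only through a strip of width
about $1/|\theta|$ around the $x_1$-axis.  Reveal the noise in the
strip, working outward, and follow the conditional probability of $A$
divided by $\P [A]$.  Suppose that revealing all of $B(r)$ can raise
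this ratio to at most $r^a$.  At distance $r$ the plane has room for
about $r |\theta|$ disjoint rotated copies of the strip, and $A$ does
not favor any of them.  The expected quadratic variation gained at
that distance is therefore at most $r^a / (r |\theta|)$, which is
summable over dyadic $r$ when $a < 1$.
\end{quotation}
In the formal statement $A$ may depend on a slowly widening
neighborhood of the plane.  This is needed for Theorem~\ref{th nodal}.

\begin{lem} \label{lem mart}
Let $a , \dd , \kappa > 0$ with $a + \dd < 1$, and let
$N = \{ x : |x_3| \leq 4 |x|^\dd \}$.  Suppose that the event $A$ has
positive probability and satisfies:
\begin{quote}
$(i)$ $A \in \F_N$;

$(ii)$ $A$ is invariant under rotations about the $x_3$-axis;

$(iii)$ $\P [A \mid \F_{B(r)}] \leq \kappa r^a \, \P [A]$ for all
$r \geq 1$.
\end{quote}
Set $b = a / (1 - \dd) < 1$.  Then for $0 < |\theta| \leq 1$,
$$\P [A \cap A^\theta] \leq C |\theta|^{-b} \, \P [A]^2 ,$$
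where $C$ depends only on $a , \dd$ and $\kappa$.
\end{lem}

\noindent{\sc Proof:}  Let $\rho = \one_A / \P [A]$ and
$T = N \cap N^\theta$.  By $(i)$ and~(\ref{eq product}),
$$\E [\rho \, \rho^\theta] = \E [\rho_T \, (\rho^\theta)_T] \leq
   \Vert \rho_T \Vert \, \Vert (\rho^\theta)_T \Vert .$$
The second factor is the first with $-\theta$ in place of $\theta$,
so it suffices to show that $\Vert \rho_T \Vert^2 \leq
C |\theta|^{-b}$.

Write $B_j = B(2^j)$.  Since $\rho \geq 0$ has mean one, $(iii)$ gives
\begin{equation} \label{eq ball}
\Vert \rho_{B_j} \Vert^2 \leq \kappa 2^{aj} .
\end{equation}
The martingale $M_j = \rho_{T \cap B_j}$, $j \geq 0$, converges to
$\rho_T$, so
\begin{equation} \label{eq QV}
\Vert \rho_T \Vert^2 = \Vert M_0 \Vert^2 + \sum_{j \geq 0}
   \Vert M_{j+1} - M_j \Vert^2 ,
\end{equation}
and the first term is at most $\kappa$.  For $U \subseteq B_{j+1}
\setminus B_j$ put
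$$\Delta (U) = \rho_{B_j \cup U} - \rho_{B_j} ,$$
and let $T_j = T \cap (B_{j+1} \setminus B_j)$.
By~(\ref{eq product}), $M_{j+1} - M_j = \Delta (T_j)_T$, whence
$\Vert M_{j+1} - M_j \Vert \leq \Vert \Delta (T_j) \Vert$.

A point of $T_j$ is within $8 \cdot 2^{\dd j}$ of both $H$ and
$H^\theta$.  It is thus within $C 2^{\dd j} / |\theta|$ of the
$x_1$-axis, while its distance from the origin is at least $2^j$.
When $|\theta| 2^{(1-\dd) j}$ is large, its longitude about the
$x_3$-axis is therefore within $C / (|\theta| 2^{(1-\dd) j})$ of $0$
or $\pi$.  It follows that there are pairwise disjoint images
$U_1 , \ldots , U_m$ of $T_j$ under rotations about the $x_3$-axis,
with
$$m \geq \max \{ 1 , \, C^{-1} |\theta| \, 2^{(1 - \dd) j} \} .$$
Given $\F_{B_j}$, the variables $\Delta (U_i)$ are independent with
mean zero, so they are orthogonal.  By $(ii)$ each has the same norm
as $\Delta (T_j)$.  Each is an orthogonal projection of
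$\rho_{B_{j+1}}$, so $\E [\rho_{B_{j+1}} \Delta (U_i)] = \Vert \Delta
(U_i) \Vert^2$.  Bessel's inequality and~(\ref{eq ball}) now give
$$m \, \Vert \Delta (T_j) \Vert^2 \leq \Vert \rho_{B_{j+1}} \Vert^2
   \leq \kappa 2^{a(j+1)} .$$
Substituting in~(\ref{eq QV}),
$$\Vert \rho_T \Vert^2 \leq C \sum_{j \geq 0} 2^{aj} \min \left \{
   1 , \, \frac{1}{|\theta| \, 2^{(1 - \dd) j}} \right \} .$$
Since $0 < a < 1 - \dd$, the terms grow geometrically until
$2^{(1-\dd) j}$ reaches $1 / |\theta|$ and decay geometrically
afterwards.  The sum is at most $C |\theta|^{-b}$.  $\Cox$

The lemma is applied through the following proposition, whose proof
is the usual energy argument and is given in the appendix.

\begin{pr} \label{pr energy}
Let $\EE_n$ be a decreasing sequence of random closed subsets of $\R$
and let $A_n$ be events with $\{ \theta \in \EE_n \} = A_n^\theta$.
Suppose that for infinitely many $n$ the event $A_n$ satisfies the
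hypotheses of Lemma~\ref{lem mart}, with $a , \dd , \kappa$
independent of $n$.  Then for each nondegenerate interval $I$ and
each $\gamma \in (0 , 1-b)$ there is an event of positive probability
on which $\dim (I \cap \bigcap_n \EE_n) \geq \gamma$.
\end{pr}

\section{Proof of the arm estimate}

Condition $(iii)$ of Lemma~\ref{lem mart} is what one expects with
$a = 1$, because an arm from $D(r)$ must start in one of $O(r)$ unit
discs along $\partial D(r)$.  The improvement to $a < 1$ comes from
the fact that critical curves are much longer than their diameters.

To treat both main theorems at once, I first say what is needed of
$Z$.  Let $S_j = \{ x \in H : 2^j \leq |x| \leq 2^{j+1} \}$.  Call an
invariant set $Z$ {\em $(p,c,\dd)$-approximable} if for all large $j$
there are random closed sets $Z_j$ and events $E_j$ and $G_j$ with the
following properties.
\begin{quote}
(A1) $Z_j$ is local with range $2^{\dd j}$, and $E_j \in
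\F_{B(2^{j+3})}$.  The event $G_j$ is determined by the noise within
$2^{\dd j} + 1$ of $S_j$ and is invariant under rotations about the
$x_3$-axis.  The set of $\theta$ for which $G_j^\theta$ occurs is a
random closed set.

(A2) $\P [E_j^c] + \P [G_j^c] \leq C 4^{-j}$.

(A3) If $E_i$ occurs for all $i \geq j$, then $Z \cap S_j \subseteq
Z_j$.  If moreover $\theta$ is such that $G_i^\theta$ occurs for all
$i \geq j$, then there is a continuous map
$$\pi : \bigcup_{i \geq j} (Z_i \cap S_i^\theta) \rightarrow
   Z \cap H^\theta$$
that moves no point by more than 1.

(A4) $Z_j$ crosses $S_j$ with probability at least $c$.  For
$2^{j/2} \leq w \leq 2^j$, it crosses a $4w \times w$ rectangle in $H$
with probability at most $p$.
\end{quote}
On a first reading one may take $Z_j = Z$, with $E_j$ and $G_j$
certain and $\pi$ the identity.

\begin{pr} \label{pr main}
For every $p < 1$ and $c > 0$ there are $\dd \in (0 , 1/4)$ and
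$\gamma > 0$ such that~(\ref{eq main}) holds almost surely for every
$(p,c,\dd)$-approximable $Z$.
\end{pr}

This will follow from two lemmas.  A {\em unit square} means a closed
square of the standard grid in $H$.

\begin{lem} \label{lem wiggle}
For every $p < 1$ and $\eta > 0$ there are $\ee \in (0,1)$ and $s_0$
with the following property.  Let $s_0 \leq s \leq r$ and let $Y$ be
a random closed subset of $H$ whose law is invariant under isometries.
Suppose that the restrictions of $Y$ to compact sets at mutual
distances at least $s$ are independent, and that for $s \leq w \leq r$
the set $Y$ crosses a $4w \times w$ rectangle with probability at most
$p$.  Then with probability at least $1 - \eta$, every continuum in
$Y \cap D(3r)$ of diameter at least $r$ meets at least
$(r/4) (r/s)^\ee$ unit squares.
\end{lem}

Given $p$ and $c$, let $\eta = \min \{ c/2 , 1/64 \}$, take $\ee$ from
Lemma~\ref{lem wiggle}, and set
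$$a = 1 - \ee / 2 , \qquad \dd = \ee / 4 .$$
For $j < n$, let $\Gamma_{j,n}$ be the event that $\bigcup_{j \leq i
< n} (Z_i \cap S_i)$ contains a continuum joining $\partial D(2^j)$ to
$\partial D(2^n)$.  For $j \geq n$ let $\Gamma_{j,n}$ be the certain
event.  These events increase with $j$ and decrease with $n$.
By~(A1), $\Gamma_{j,n}$ is independent of $\F_{B(2^{j-1})}$ once $j$
is large.

\begin{lem} \label{lem arm}
Let $Z$ be $(p,c,\dd)$-approximable.  For every sufficiently large $k$
there is a $\kappa$ such that for infinitely many $n$ the event
$$A_n = \Gamma_{k,n} \cap G_k \cap G_{k+1} \cap \cdots \cap G_n$$
has positive probability and satisfies condition $(iii)$ of
Lemma~\ref{lem mart}.
\end{lem}

\noindent{\sc Proof of Proposition}~\ref{pr main}:  Fix a large $k$.
A point $x$ within $2^{\dd i} + 1$ of $S_i$, $i \geq k$, has
$|x| \geq 2^{i-1}$ and hence $|x_3| \leq 4 |x|^\dd$.  Thus $A_n$
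satisfies $(i)$ of Lemma~\ref{lem mart}.  It satisfies $(ii)$ by~(A1),
and Lemma~\ref{lem arm} supplies $(iii)$.  The sets
$\EE_n = \{ \theta : A_n^\theta \mbox{ occurs} \}$ decrease.  They are
closed, by~(A1) and because a Hausdorff limit of continua is a
continuum.  Proposition~\ref{pr energy} therefore applies, say with
$\gamma = (1-b)/2$.

I claim that $\bigcap_n \EE_n \subseteq \EE$ almost surely.  By~(A2)
and Borel--Cantelli there is a random $j \geq k$ such that $E_i$
occurs for all $i \geq j$.  Let $\theta \in \bigcap_n \EE_n$ and
$Y = \bigcup_{i \geq j} (Z_i \cap S_i^\theta)$.  For each $n > j$,
consider the points of modulus $2^j$ that are joined to
$\partial B(2^n)$ by a continuum in $Y \cap B(2^n)$.  These form a
decreasing sequence of nonempty compact sets, and a point common to
all of them lies in an unbounded component of $Y$.  The map $\pi$
of~(A3) carries this component to an unbounded connected subset of
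$Z \cap H^\theta$, proving the claim.

For each interval $I$ there is thus an event of positive probability
on which $\dim (\EE \cap I) \geq \gamma$.  Translation along the
$x_1$-axis does not change $\EE$ and acts ergodically on the noise,
so almost surely some translate of this event occurs.  Letting $I$
range over intervals with rational endpoints gives~(\ref{eq main}).
$\Cox$

The two lemmas are proved next.

\noindent{\sc Proof of Lemma}~\ref{lem wiggle}:  Let $M$ be a large
integer, let $s_0 = M$ and define $\ee$ by $M^\ee = 1 + 1/M$.  Write
$r = M^l r_0$ with $s \leq r_0 < Ms$, and put
$$r_i = M^i r_0 , \qquad n_i = (M+1)^i r_0 / 2 .$$
Let $D(x,t)$ be the closed disc of radius $t$ about $x$.  Call $x$
{\em $i$-bad} if $Y \cap D(x , 3 r_i)$ contains a continuum of
diameter at least $r_i$ that meets fewer than $n_i$ unit squares.
No point is $0$-bad.  I will show by induction that for $i \leq l$,
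each point is $i$-bad with probability at most $M^{-5}$.  This is
enough, since $M^{-5} \leq \eta$ for large $M$ and
$n_l = (r/2) (r / r_0)^\ee \geq (r/4) (r/s)^\ee$.

Fix $i < l$ and $x$, write $t = r_i$, and let $V = t \Z^2 \cap
D(x , 4Mt)$, a set of $O(M^2)$ points.  There are two events to be
excluded.  The first is that $V$ contains two $i$-bad points more than
$7t$ apart.  By independence and induction this has probability at
most $C M^4 M^{-10}$.  For the second, let $w = 64 \sqrt{M} \, t$.
To each pair of points of $V$ associate the rectangle of length $Mt/2$
and width $w$ that is centered at their midpoint and has its long
sides parallel to the segment joining them.  The second event is that
$Y$ crosses one of these rectangles.  Such a crossing contains
crossings of at least $\sqrt{M} / 1000$ prescribed $4w \times w$
rectangles at mutual distances at least $t$.  Since $s \leq w \leq r$,
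the second event has probability at most
$C M^4 p^{\sqrt{M} / 1000}$.  For large $M$ the two probabilities add
up to at most $M^{-5}$.

Suppose that neither event occurs.  Let $K \subseteq Y \cap
D(x , 3Mt)$ be a continuum of diameter at least $Mt$, attained at the
points $u$ and $v$.  There must be a $z \in K$ with
\begin{equation} \label{eq detour}
|u - z| + |z - v| > |u - v| + 200 t .
\end{equation}
Otherwise $K$ would lie in an ellipse with foci $u , v$ and semi-minor
axis at most $30 \sqrt{M} \, t$.  Having diameter $|u-v|$, it would
lie within that distance of the segment $uv$.  It would then cross the
rectangle associated with the points of $V$ nearest to $u$ and $v$.

Draw the three mutually tangent discs with centers $u , v , z$.  The
one at $u$ has radius $(|u-v| + |u-z| - |v-z|)/2$, and similarly for
the others.  Their interiors are disjoint, and by~(\ref{eq detour})
their radii add up to more than $(M + 100) t$.  In a disc of radius
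$R$, take the rings of points whose distance from the center lies in
$[m(t+2) , m(t+2) + t]$, for $0 \leq m < \lfloor R / (t+2) \rfloor$.
As $t \geq M$, the three discs provide at least
$$\frac{(M + 100) \, t}{t+2} - 3 \geq M + 90$$
rings.  No unit square meets two of them.

The continuum $K$ runs from the center of each disc to its boundary.
Each ring therefore contains a subcontinuum of $K$ that has diameter
at least $t$ and lies in a disc of radius $t$, hence in $D(y , 3t)$
for some $y \in V$.  The discs $D(y , 3t)$ about the $i$-bad points of
$V$ have a union of diameter at most $13t$, which meets at most 15
rings about each center.  In each of the remaining rings, of which
there are at least $M + 45$, the set $K$ meets at least $n_i$ unit
squares.  So $K$ meets at least $n_{i+1}$ unit squares, and $x$ is not
$(i+1)$-bad.  $\Cox$

\noindent{\sc Proof of Lemma}~\ref{lem arm}:  Constants in this proof
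do not depend on $j$, $k$ or $n$.  Let $\alpha_n$ be the probability
that some continuum in $Z \cap H$ joins $D(2)$ to $\partial D(2^n)$.
Let $F_j = E_j^c \cup G_j^c$.  Let $L_j$ be the event that every
continuum in $Z_j \cap S_j$ of diameter at least $2^j$ meets at least
$2^{(2-a) j} / 4$ unit squares.  Lemma~\ref{lem wiggle}, applied to
$Z_j \cap H$ with $r = 2^j$ and $s = 2^{j/2}$, gives
$\P [L_j^c] \leq \eta$ for large $j$.  Both $F_j$ and $L_j$ belong to
$\F_{B(2^{j+3})}$, so each is independent of $\Gamma_{j+4,n}$.

The following count will be used twice.  Let $Q_{j,m}$ be the event
that at least $2^{(2-a) j} / 4$ of the unit squares meeting $S_j$ have
a center $x$ for which some continuum in $Z \cap H$ joins $D(x,2)$ to
$\partial D(x , 2^m)$.  There are $O(4^j)$ such squares, so by
translation invariance and Markov's inequality,
\begin{equation} \label{eq count}
\P [Q_{j,m}] \leq C 2^{aj} \alpha_m .
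\end{equation}

First take $j = n+2$ with $n$ large.  By~(A2) and~(A4), with
probability at least $c/3$ the set $Z_j$ crosses $S_j$, the event
$L_j$ occurs, and no $F_i$ with $i \geq j$ occurs.  The image of the
crossing under $\pi$ is then a continuum in $Z \cap H$ of diameter at
least $2^j - 2$.  It passes within 2 of the center of every unit
square that the crossing meets, so $Q_{j,n}$ occurs.
By~(\ref{eq count}),
\begin{equation} \label{eq lower}
\alpha_n \geq C^{-1} 2^{-an} .
\end{equation}
Since $a < 1$, there are infinitely many $n$ with
$\alpha_{n-1} \leq 2 \alpha_n$.  Fix such an $n$ and write
$\beta_j = \P [\Gamma_{j,n}]$.

Next let $j \leq n - 4$ be large.  If $\Gamma_{j,n}$ and $L_j$ occur
and no $F_i$ with $i \geq j$ does, then the same use of $\pi$ shows
that $Q_{j , n-1}$ occurs.  Since $\Gamma_{j,n} \subseteq
\Gamma_{i+4,n}$ for $i \geq j$, independence and~(\ref{eq count}) give
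\begin{equation} \label{eq rec}
\beta_j \leq C 2^{aj} \alpha_n + \eta \beta_{j+4} +
   C \sum_{i \geq j} 4^{-i} \beta_{i+4} .
\end{equation}
For $j > n - 4$ this holds as well, by~(\ref{eq lower}) and
$\beta_j \leq 1$.  Let $\Lambda = \sup_{j \geq j_0} 2^{-aj} \beta_j$,
which is finite.  From~(\ref{eq rec}),
$$\Lambda \leq C \alpha_n + 16 \eta \Lambda + C 4^{-j_0} \Lambda .$$
Recall that $16 \eta \leq 1/4$, and fix $j_0$ so large that the last
term is at most $\Lambda / 4$.  Then
\begin{equation} \label{eq beta}
\beta_j \leq C_1 2^{aj} \alpha_n \quad \mbox{for all } j \geq j_0 .
\end{equation}

It remains to compare $\alpha_n$ with $\P [A_n]$.  Let $j_0 \leq k <
n$ and suppose that a continuum in $Z \cap H$ joins $D(2)$ to
$\partial D(2^n)$.  If no $F_i$ with $i \geq k$ occurs, then $A_n$
occurs by the first part of~(A3).  Otherwise there is almost surely a
last $i \geq k$ for which $F_i$ occurs, and then $\Gamma_{i+4,n}$
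occurs for the same reason.  Hence
$$\alpha_n \leq \P [A_n] + C \sum_{i \geq k} 4^{-i} \beta_{i+4}
   \leq \P [A_n] + C 2^{-k} \alpha_n ,$$
using~(\ref{eq beta}).  For large $k$ this gives $\P [A_n] \geq
\alpha_n / 2 > 0$.

Finally, given $r \geq 1$, let $j$ be the least integer with
$j \geq k$ and $2^{j-1} \geq r$.  The event $A_n$ is contained in
$\Gamma_{j,n}$, which is independent of $\F_{B(r)}$.  Therefore
$$\P [A_n \mid \F_{B(r)}] \leq \beta_j \leq 2 C_1 2^{aj} \, \P [A_n]
   \leq \kappa r^a \, \P [A_n] ,$$
with $\kappa$ depending on $k$ but not on $n$ or $r$.  $\Cox$

\section{Proof of the main theorems}

\noindent{\sc Proof of Theorem}~\ref{th local}:  If the hypothesis of
Proposition~\ref{pr block}$(ii)$ holds for some $r \geq 3 \ell$, then
each fixed $\theta$ is almost surely in $\EE$.  By Fubini's theorem
$\EE$ has full measure and there is nothing more to prove.

Otherwise every large $4w \times w$ rectangle is crossed with
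probability at most $1 - p_0$.  Since $Z$ is not subcritical in the
plane, Proposition~\ref{pr block}$(i)$ shows that $Z$ crosses $S_j$
with probability at least $p_0$ for all large $j$.  Take $Z_j = Z$
and let $E_j$ and $G_j$ be certain.  Then $Z$ is
$(1 - p_0 , p_0 , \dd)$-approximable for every $\dd > 0$, and
Proposition~\ref{pr main} finishes the proof.  $\Cox$

For Theorem~\ref{th nodal}, let $p = 2/3$ and $c = 1/36$, and take
$\dd$ from Proposition~\ref{pr main}.  Let $\chi$ be a smooth radial
function that equals 1 on $B(1/2)$ and vanishes outside $B(1)$, and
define
$$f_j = \left ( q \cdot \chi (2^{-\dd j} \, \cdot \,) \right ) * W .$$
Smooth versions of $f$ and $f_j$ are used throughout.  Write
$\nabla_H$ for the gradient along $H$.  The following estimates are
proved in the appendix.

\begin{lem} \label{lem gauss}
Almost surely $f_j \rightarrow f$ in $C^1$ on compact sets.  For large
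$j$:
\begin{quote}
$(i)$ with probability at least $1 - 4^{-j}$,
$$|f_{j+1} - f_j| + |\nabla f_{j+1} - \nabla f_j| \leq 2^{-7j-1}
   \quad \mbox{on } B(2^{j+2}) ;$$

$(ii)$ with probability at least $1 - C 4^{-j}$,
$$|f_j| + |\nabla_H f_j| \geq 2^{-6j} \quad \mbox{on } D(2^{j+2}) ;$$

$(iii)$ two given opposite sides of a square in $H$ are joined within
the square by a path in $\{ f_j > 0 \}$ with probability $1/2$.
\end{quote}
\end{lem}

\noindent{\sc Proof of Theorem}~\ref{th nodal}:  It suffices to show
that $Z = \{ f = 0 \}$ is $(p,c,\dd)$-approximable.  Let
$Z_j = \{ |f_j| \leq 2^{-7j} \}$.  Let $E_j$ be the event in
Lemma~\ref{lem gauss}$(i)$, and let $G_j$ be the event that the
inequality in $(ii)$ holds at all points of $H$ within distance 1 of
$S_j$.  Conditions~(A1) and~(A2) are immediate.

For~(A3), suppose that $E_i$ occurs for all $i \geq j$.  Summing the
differences shows that for each $i \geq j$,
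\begin{equation} \label{eq close}
|f - f_i| + |\nabla f - \nabla f_i| \leq 2^{-7i} \quad \mbox{on }
   B(2^{i+2}) .
\end{equation}
In particular $Z \cap S_j \subseteq Z_j$.  Suppose also that
$G_i^\theta$ occurs for all $i \geq j$, and let $g$ be the restriction
of $f$ to $H^\theta$.  For $x \in Z_i \cap S_i^\theta$, solve
$$y(0) = x , \qquad y'(t) = - g(x) \, \frac{\nabla g (y(t))}
   {|\nabla g (y(t))|^2} , \qquad 0 \leq t \leq 1 .$$
Along the solution $g(y(t)) = (1-t) g(x)$, which has modulus at most
$2 \cdot 2^{-7i}$.  As long as $|y(t) - x| \leq 1$, the event
$G_i^\theta$ and~(\ref{eq close}) give $|\nabla g (y(t))| \geq 2^{-6i}
- 3 \cdot 2^{-7i}$, so $|y'(t)| \leq 1/2$ for large $i$.  The solution
therefore exists up to time 1, and $\pi (x) = y(1)$ is a zero of $g$
within $1/2$ of $x$.  The equation does not involve $i$ and its
solution depends continuously on $x$.  This proves~(A3).

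For the upper bound in~(A4), center the rectangle at the origin.
Suppose that $Z_j$ crosses it and that the event in
Lemma~\ref{lem gauss}$(ii)$ occurs.  The same flow, with $f_j$ in
place of $f$, moves the crossing by at most $1/2$ into
$\{ f_j = 0 \}$.  The image joins the left and right sides of the
central square of side $w + 2$ within that square.  No path in
$\{ f_j > 0 \}$ can then join the top of the square to the bottom.
By $(iii)$, the crossing probability is at most
$1/2 + C 4^{-j} \leq 2/3$.

For the lower bound write $r = 2^j$.  Divide the left side of a square
of side $3r$ into three equal intervals.  By $(iii)$, one of them is
joined to the right side by a positive path in the square with
probability at least $1/6$.  Translate so that this interval is
$\{ r/2 \} \times [-r/2 , r/2]$, which lies in $D(r)$.  Then with
probability at least $1/6$ there is a path in $\{ f_j > 0 \} \cap
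\{ x_1 \geq r/2 \}$ that crosses $S_j$.  By symmetry the same is true
of $\{ f_j < 0 \} \cap \{ x_1 \leq -r/2 \}$.  These two events are
independent, since $2 \cdot 2^{\dd j} < r$.  When both occur,
$\{ f_j = 0 \}$ crosses $S_j$: if not, some loop in $S_j$ around the
origin would avoid $\{ f_j = 0 \}$ and yet meet both paths.  Thus
$Z_j$ crosses $S_j$ with probability at least $1/36$.  $\Cox$

\section{Appendix: proofs of the routine facts}

\noindent{\sc Proof of Proposition}~\ref{pr block}:  For $(i)$, call
$v \in r \Z^2$ open if $Z$ crosses the annulus in $H$ with center $v$
and radii $r$ and $2r$.  A continuum in $Z \cap H$ of diameter greater
than $4r$ makes $v$ open whenever it meets the closed square of side
$r$ centered at $v$.  The vertices whose squares it meets form a
connected set, diagonal steps allowed.  Vertices at mutual distances
greater than $5r$ are independent, so a given self-avoiding path of
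$m$ vertices is open with probability at most $p_0^{m/121}$.  There
are at most $8^m$ such paths from a given vertex, which gives
exponential decay when $p_0$ is small.

For $(ii)$, center a square of side $r$ at each point of $3r \Z^2$.
The two squares at the ends of an edge of this lattice span a
$4r \times r$ rectangle.  Call the edge open if $Z$ crosses the
rectangle and also crosses both squares in the transverse direction.
This has probability at least $1 - 3 p_0$.  The crossings belonging to
adjacent open edges lie in one component of $Z \cap H$.  The range of
dependence of the edges is bounded by an absolute constant, so for
small $p_0$ the Peierls argument gives an infinite open path with
positive probability.  By ergodicity the probability is one.  $\Cox$

\noindent{\sc Proof of Proposition}~\ref{pr energy}:  We may assume
that $I$ is closed and has length $|I| \leq 1$.  Consider only those
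$n$ for which the hypotheses hold.  Let $\mu_n$ be Lebesgue measure on
$\EE_n \cap I$ divided by $\P [A_n]$, and let
$$J_n = \int \!\! \int |\theta - \theta'|^{-\gamma} \,
   d\mu_n (\theta) \, d\mu_n (\theta') .$$
Then $\E \mu_n (I) = |I|$, while Lemma~\ref{lem mart} and rotation
invariance give
$$\E \, \mu_n (I)^2 \leq \E J_n \leq C \int_I \int_I
   |\theta - \theta'|^{- \gamma - b} \, d\theta \, d\theta' \leq C .$$
By the Paley--Zygmund and Markov inequalities there are constants
$c' , C' > 0$ such that the event $\{ \mu_n (I) \geq |I|/2 , \,
J_n \leq C' \}$ has probability at least $c'$.  With probability at
least $c'$ it occurs for infinitely many $n$.  A weak limit point of
the corresponding measures is nonzero.  It is carried by each of the
closed sets $\EE_n \cap I$, and has finite $\gamma$-energy by lower
semicontinuity.  A set carrying such a measure has dimension at least
$\gamma$; see \cite[Chapter 4]{MP}.  $\Cox$

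\noindent{\sc Proof of Lemma}~\ref{lem gauss}:  Since $q$ is a
Schwartz function, every derivative of the stationary field $f - f_j$
has variance $O(2^{-mj})$ for every $m$.  The Sobolev inequality on
each of $O(8^j)$ unit balls shows that the squared $C^1$ norm of
$f - f_j$ on $B(2^{j+2})$ has expectation $O(2^{-mj})$ for every $m$.
This gives the convergence and $(i)$.

In the same way, the fourth moment of the $C^2$ norm of $f_j$ on a
unit ball is bounded uniformly in $j$.  Off an event of probability
$C 4^j 16^{-j}$, the $C^2$ norm of $f_j$ on $D(2^{j+3})$ is thus at
most $2^j$.  If this bound holds and the inequality in $(ii)$ fails,
then $|f_j| + |\nabla_H f_j| \leq C 2^{-6j}$ at one of the
$O(2^{16j})$ points of $2^{-7j} \Z^2$ in $D(2^{j+3})$.  By isotropy,
$f_j (x)$ and its two partial derivatives along $H$ are independent,
and their variances converge to positive limits.  Each point therefore
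contributes probability $O(2^{-18j})$, which proves $(ii)$.

For $(iii)$, fix $j$ and the square, and let the mesh in the preceding
argument tend to zero.  This shows that almost surely the restriction
of $f_j$ to $H$ has no degenerate zero.  The same holds for its
restrictions to the four sides, and $f_j$ is almost surely nonzero at
the corners.  Exactly one of two things then happens in the square: a
positive path joins the left side to the right, or a negative path
joins the top to the bottom.  A quarter turn combined with a change of
sign exchanges these events, so each has probability $1/2$.  $\Cox$

\end{document}
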